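\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\newcommand{\cyl}{\mathcal C}
\newcommand{\Lie}{\mathcal L}
\newcommand{\p}{\partial}
\renewcommand{\Re}{\operatorname{Re}}

\title{The correlation length of near-critical 2D percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The constant in Kesten's scaling relation, which ties the correlation length to
the critical four-arm probability, is determined exactly for site percolation on
the triangular lattice.
\end{abstract}

\section{Introduction}

Color the hexagons of the honeycomb tiling independently, black with probability
$p$ and white otherwise. This is site percolation on the triangular lattice. We
give the hexagons area $1$ and make one lattice direction vertical. For $p<1/2$,
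a black path joins $0$ to a site $x$ of the vertical axis with probability
$\exp(-|x|/\xi(p)+o(|x|))$, and $\xi(p)$ is the correlation length. Let $G(r)$ be
the probability, at $p=1/2$, that four paths of alternating colors join $0$ to
the site nearest to $ir$. Our main result is the following.

\begin{theorem}\label{t.main}
For site percolation on the triangular lattice,
\[
\lim_{p\uparrow1/2}\bigl(\tfrac12-p\bigr)^2\,\xi(p)^4\,G\bigl(\xi(p)\bigr)
=\frac{\Gamma(3/8)^2}{4\cdot3^{3/4}\,\pi^{3/2}\,\Gamma(5/8)^2}\approx0.05378 .
\]
\end{theorem}

Since $G$ is comparable to the square of the four-arm probability, Kesten's
relation \cite{Ke} says that this expression stays between two positive
constants. Smirnov's theorem \cite{Sm} and the SLE computations of \cite{LSW,SW}
determine the critical exponents, among them $\xi(p)=(1/2-p)^{-4/3+o(1)}$. The
papers \cite{GPS1,GPS2,DC,DGLZ} establish the existence of limits of this kind,
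but not their values. Later exact results, such as the backbone and monochromatic
exponents \cite{NQSZ,Cai}, concern $p=1/2$. The difficulty here is that $\xi$ is
read off at distances much larger than $\xi$, where conformal invariance is lost.

In physics such a formula is called a mass--coupling relation.
Al.~Zamolodchikov \cite{Z2} and Fateev \cite{Fa} predicted these relations from
the Bethe ansatz, in particular for the Potts field theories, of which
percolation is the limit $q\to1$. See \cite{Se} for a related amplitude.

We shall see that $G(r)\sim A\,r^{-5/2}$ for some $A>0$. Theorem~\ref{t.main}
thus expresses the amplitude of $\xi$ through $A$, a constant of the critical
model. We do not compute $A$, and we do not treat other lattices.

The proof goes through a cylinder. Let $\eta$ be the solution of
\begin{equation}\label{e.eta}
\eta''+\frac{\eta'}r=e^{\eta}-r^2e^{-2\eta},\qquad r>0,
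\end{equation}
which is bounded near $0$ and satisfies $\eta(r)-\frac23\log r\to0$ as
$r\to\infty$. It is unique by the maximum principle. This is the radial
Tzitz\'eica (or Bullough--Dodd) equation, a case of Painlev\'e~III. We use one
known fact about it, the connection formula
\begin{equation}\label{e.conn}
e^{\eta(0)}=2\sqrt2\,\gamma(3/4),\qquad\text{where }\gamma(a):=\Gamma(a)/\Gamma(1-a).
\end{equation}
This value appears in \cite{CV}; for proofs see \cite{Ki,TW}.

Now give the hexagons area $\delta^2$, with $\delta$ such that $i$ is a period of
the lattice, and consider percolation with $p=1/2+\lambda\delta^{3/4}$ on the
cylinder $\cyl=\mathbb C/i\mathbb Z$. Let $\nu_\delta(\lambda)$ be the mean
number of non-contractible interfaces per unit length.

\begin{theorem}\label{t.cyl}
As $\delta\to0$, locally uniformly in $\lambda$,
\[
\nu_\delta(\lambda)\to\nu(\lambda)=\frac1{\sqrt3}-\frac{\sqrt3}2\,r\,\eta'(r),
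\qquad r=c|\lambda|,\qquad
c^2=\frac{32\,\pi^{3/2}}{3\sqrt3}\,\gamma(5/8)^2A .
\]
\end{theorem}

The function $\nu$ sees $A$ at $\lambda=0$ and sees $\xi$ as $\lambda\to\infty$,
and the differential equation carries us from one regime to the other. A
Painlev\'e equation of this sort was predicted for polymer loops by Fendley and
Saleur \cite{FS} and Zamolodchikov \cite{Z1}. A link between the Tzitz\'eica
equation and the Bethe ansatz of the relevant field theory was proposed in
\cite{DFNT}.

Our proof uses no Bethe ansatz. A small change of conformal structure affects
percolation only by reconnecting interfaces at four-arm points. We count these
reconnections with complex weights which are not the increments of any
observable, and show that the count still obeys a conservation law. This is a
probabilistic form of the non-local conserved currents of Bernard and LeClair
\cite{BL} and F.~Smirnov \cite{FSm}. The relation satisfied by our weights
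resembles the three-term relation of Khristoforov and Smirnov \cite{KS}. The
stress tensor appears as a conformal derivative in Doyon's work \cite{Do}, and
the connection between radial SLE and the Calogero--Sutherland operator is due to
Cardy \cite{Ca}.

The reader should know the Russo--Seymour--Welsh (RSW) theory and arm events, as
in \cite{No}, and the basic properties of radial $\mathrm{SLE}_6$.

\section{Weights and correlations}\label{s.weights}

Until Section~\ref{s.cyl} we take $p=1/2$. Let $\cyl_T=\{|\Re z|<T\}\subset\cyl$,
with all hexagons outside colored white. The interfaces form $L$ loops, of which
$N$ are non-contractible. For a function $F$ of the colors, $D_xF$ is its value
with $x$ black minus its value with $x$ white. Set
\[
F_1=L/2,\qquad F_2=(L-3N)/2 .
\]

Fix a horizontal line, the \emph{seam}, and remove two non-adjacent hexagons $y$
and $z$ away from it. The interfaces that end on $y$ or $z$ are \emph{strands}.
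Discard every contractible strand from a hexagon to itself. The configuration has
type $U$ if what remains is four strands from $y$ to $z$. It has type $P$ if what
remains is two strands from $y$ to $z$ and one non-contractible strand from each
hexagon to itself.

In both cases let $w$ be the signed number of upward crossings of the seam by the
strands from $y$ to $z$. Let $\Delta$ be the number of non-contractible loops to
the right of the strands minus the number to their left. Define
\[
\begin{array}{l|cc|cc}
\text{type}&e_1&g_1&e_2&g_2\\ \hline
U,\ w=4k&1&w&1&-2k\\
U,\ w=4k\pm1&1&w&1&-2k\pm1\\
U,\ w=4k+2&1&w&-2&w\\
P&0&0&3&-3w
\end{array}
\qquad\quad f_j=\sqrt3\,\Delta\,e_j+i\,g_j ,
\]
and let all these numbers be $0$ for other configurations. A \emph{weight} is one
of $e_1,e_2,f_1,f_2$.

Close up the strands in the four possible ways. One finds that $D_yD_zL$ is $2$
in type $U$ and $0$ otherwise, and that $D_yD_zN$ is $2$ in type $U$ with
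$w\equiv2\pmod4$, is $-2$ in type $P$, and is $0$ otherwise. Thus
\begin{equation}\label{e.exact}
e_j=D_zD_yF_j .
\end{equation}
Here and below we ignore configurations in which six strand ends remain at one
hexagon. They require six arms and disappear in all our limits. The table also
shows that moving $z$ upwards across the seam, or $y$ downwards, has the effect
\begin{equation}\label{e.seam}
f_j\mapsto f_j+i\mu_je_j,\qquad \mu_1=4,\quad\mu_2=-2 .
\end{equation}

\begin{lemma}\label{l.hex}
Replace $z$ by a small disk with six strand ends, numbered counterclockwise. Let
$f(k)$ be the weight obtained when ends $k$ and $k+1$ are joined inside the disk
and the other four end at $z$. Then, with $\omega=e^{2\pi i/3}$,
\[
\sum_{k=1}^6\omega^kf(k)=0 .
\]
\end{lemma}

\begin{proof}
By \eqref{e.exact}, $e_j(k)+e_j(k+3)$ is the value of $D_yF_j$ with the disk
black minus its value with the disk white. This does not depend on $k$, which
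proves the lemma for $e_j$. For $f_j$ we may therefore move the seam and ignore
the loops already present.

Suppose that some strand from the disk to itself is contractible. Then either all
six weights vanish, or such a strand joins neighbors $k$ and $k+1$. In the latter
case $f(k-1)=f(k)=f(k+1)$ and the other three weights vanish.

Now suppose that there is no such strand. Unless all weights vanish, $y$ is
joined to the disk and lies on one side of all strands from the disk to itself.
The symmetry $z\mapsto-z$ changes the sign of $f_j$, so assume that $y$ is on the
left. There are two cases.

(a) Ends $1,\dots,4$ lead to $y$, and $5$ is joined to $6$, leaving downwards.
Then $k=4,5,6$ give type $U$ with $(w,\Delta)=(w_0-1,0),(w_0,1),(w_0+1,0)$. For
$f_1$ the claim is $\sqrt3+i(\omega-\omega^{-1})=0$. For $f_2$ we may take
$w_0=-l$ with $0\le l\le3$. If $l\ge1$, the left end of the cylinder lies between
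strands $l$ and $l+1$, and $k=l$ gives type $P$ with $w=1-l$. The remaining
weights vanish, and each row of the following table satisfies the relation.
\[
\begin{array}{c|cccc}
l&f_2(4)&f_2(5)&f_2(6)&f_2(l)\\ \hline
0&-i&\sqrt3&i&\\
1&-2i&\sqrt3-i&0&0\\
2&3i&-2\sqrt3-2i&-i&3i\\
3&2i&\sqrt3+3i&-2i&6i
\end{array}
\]

(b) Ends $1,2$ lead to $y$, while $3$ is joined to $6$ and $4$ to $5$, both
leaving downwards. Then $f_1=0$. The values $k=2,4,6$ give type $P$ with
$(w,\Delta)=(w_0-1,0),(w_0,1),(w_0+1,0)$, and the other weights vanish. Up to a
common additive constant the three values of $f_2$ are $3i,\,3\sqrt3,\,-3i$, and
$i\omega^2+\sqrt3\,\omega-i=0$.
\end{proof}

A \emph{piece} is a simply connected domain $\Omega$ with an even number of
marked prime ends, its \emph{legs}, at which the boundary color changes. It comes
with an \emph{exterior}: the topological data of an embedding of $\Omega$ as a
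disk in $\cyl_T$ avoiding the seam, and of the interfaces outside this disk. The
point $y$ either lies in $\Omega$ or belongs to the exterior. Percolation in
$\Omega$ then determines the weights. Conformal maps carry the exterior along.

Pieces arise by exploration. Given a disk $B(z,\rho)$, reveal everything outside
a fixed larger disk, and follow each interface that enters the larger disk until
it leaves again or reaches $B(z,\rho)$. The unrevealed component containing $z$
is a piece $\Omega_\rho(z)$. It has $m$ or more legs only if $m$ alternating arms
cross the annulus.

We use two standard facts.

\medskip\noindent
(F1) \emph{For $m=4,6$, the probability of $m$ alternating arms from radius $r$
to radius $R$ is at most $C(r/R)^{(m^2-1)/12}$, and four arms join a hexagon to
distance $1$ with probability asymptotic to a multiple of $\delta^{5/4}$}
\cite{DGLZ}. \emph{The upper bound for $m=4$ holds uniformly in $p$}
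\cite{Ke,No}.

\medskip\noindent
(F2) \emph{Take $k$ distinct points in a piece or in $\cyl_T$. Let $F$ be a
bounded function of the topological type of the non-contractible loops and of the
macroscopic interfaces issued from the legs and these points. Suppose that $F=0$
unless each point has four macroscopic arms. Then
$\langle F\rangle:=\lim\delta^{-5k/4}\E[F]$ exists, locally uniformly in the
points and in the marked domain (Carath\'eodory topology). It is conformally
covariant, with a factor $|\phi'|^{5/4}$ at each point. The same holds jointly
with a partial exploration, and then $\phi$ need only be conformal near the
explored region.}

\medskip\noindent
Fact (F2) is the argument of \cite{GPS1}, applied at each point in turn; see also
\cite{CF}. By the coupling and ratio limit theorems there, replacing a hexagon by
a disk of small radius $\rho$ multiplies $\E[F]$ by
$(C+o(1))(\rho/\delta)^{5/4}$. The resulting quantity converges to a conformally
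invariant one by \cite{CN}, and conformal maps send small disks to almost round
disks.

By conditioning, a correlation is an average of correlations in the pieces
$\Omega_\rho$. The average is with respect to a signed measure if operators $D_x$
act outside, and its total mass is bounded in Appendix~\ref{a.bounds}. The
appendix also deals with the fact that $f_j$ is unbounded on the cylinder.

For a weight $f$ and $x=(x_1,\dots,x_n)$, put
\[
a(z;x;y)=\langle D_{x_1}\cdots D_{x_n}f(y,z)\rangle,\qquad
C_n(x;y)=\langle D_{x_1}\cdots D_{x_n}D_yF_j\rangle ,
\]
and let $a_i(x;y)$ be $a$ with $z=x_i$ and the other $n-1$ points in place of
$x$. For $f=e_j$ we have $a_i=C_n$. The correlation $C_0$ makes sense because, by
color symmetry, $D_yL$ has mean zero on the event that fewer than four strands
leave a small disk about $y$. Finally, (F2) in large disks shows that the
correlation of type $U$ in the plane is $A|z-y|^{-5/2}$. This is the constant $A$
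of the introduction.

By Appendix~\ref{a.bounds}, the only non-integrable singularity of $a_i$ occurs
when $x_i$ is much closer to $y$ than the other points are. Let $\chi$ be smooth,
equal to $1$ near $0$ and to $0$ on $[1,\infty)$.

\begin{lemma}\label{l.fp}
In a piece containing $B(y,d)$, let $M(y)$ be the mean weight of an infinitesimal
pattern of type $U$ at $y$. There is a constant $c_\chi$ such that, for
$\rho<d/2$,
\[
\Bigl|\rho^{1/2}\!\int\Bigl[\chi\Bigl(\frac{|z-y|}\rho\Bigr)-
\chi\Bigl(\frac{2|z-y|}\rho\Bigr)\Bigr]a(z;y)\,d^2z-c_\chi M(y)\Bigr|
\le C\,(\rho/d)^{3/5}\max|f| .
\]
\end{lemma}

\begin{proof}
Both terms are bounded, and both are martingales under exploration. Explore
towards $y$ until at most two legs remain. The probability that this has not
happened at radius $r$ is $O((r/d)^{5/4})$. So it suffices to treat pieces with
at most two legs.

Suppose first that all patterns of type $U$ have weight $1$. Then
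$a=A|z-y|^{-5/2}(1+O((\rho/d)^{5/4}))$, since the boundary is felt only through
four arms. This fixes $c_\chi$ and settles pieces without legs.

With two legs, the weight is constant if the exterior arc joining them is
contractible. Otherwise it is a constant plus an odd part. The odd part is
$\pm\sqrt3$ when the strands lie on one side of the interface between the legs,
and $\pm i$ when one strand runs along the exterior arc. It changes sign when the
legs are exchanged. It remains to consider this odd part.

Explore from one leg by radial $\mathrm{SLE}_6$ towards $y$. The angle between
the legs, as seen from $y$, satisfies $dY=\cot(Y/2)\,dt-\sqrt6\,dB$. We may
assume that $Y\le\pi$, and we stop when $Y\in\{0,\pi\}$. Since
$e^{243t/400}\cos(9Y/20)$ is a supermartingale, the stopping time exceeds $t$
with probability $O(e^{-243t/400})$, and $243/400>3/5$.

If we stop at $Y=0$, no legs remain. If we stop at $Y=\pi$, with conformal radius
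$r$, the conformal involution $\iota$ fixing $y$ exchanges the legs. Hence
$M(y)=0$ and $a(z;y)=-|\iota'(z)|^{5/4}a(\iota(z);y)$. As
$\iota(z)=2y-z+O(|z-y|^2/r)$, a change of variables shows that the first term in
the lemma is $O(\rho/r)$. Summing over $r$ completes the proof.
\end{proof}

Consequently, the integral of $a_i$ against a test function, with the cutoff
$1-\chi(|x_i-y|/\rho)$, equals $\alpha\rho^{-1/2}+\beta+o(1)$ as $\rho\to0$.
(When other points are present, let $d$ be their distance from $y$ and condition
on the outside of $B(y,d/2)$. The resulting factor $d^{-1/2}$ is integrable.)
From now on $a_i$, and likewise $C_1$, denotes the distribution given by the
\emph{finite part} $\beta$. It is still conformally covariant. Indeed, apart from
a dilation, a conformal map changes the cutoff by $O(\rho)$, and hence the
integral by $O(\rho^{1/2})$.

\section{A conservation law}

An \emph{observable} assigns to each piece $\Omega$ a distribution $O$ in some
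points of $\Omega$, with the following properties.
\begin{itemize}
\item[(O1)] It is conformally covariant, with a factor
$(\phi')^h\,\overline{\phi'}^{\,\bar h}$ at each point. We call $(h,\bar h)$ the
\emph{exponents} at that point.
\item[(O2)] Its value on a test function is a martingale under explorations that
stay away from the support.
\item[(O3)] In the unit disk, for test functions supported in a given compact
set, this value is continuous in the legs and is bounded by a $C^k$ norm,
uniformly over legs and exteriors with weights of a given size.
\end{itemize}
The next lemma shows that few exponents are possible. For legs
$e^{i\theta_1},\dots,e^{i\theta_m}$ on the unit circle, with
$\theta_1<\dots<\theta_m<\theta_1+2\pi$, let $\bar\theta$ be the mean of the
$\theta_k$, and let $V(\theta)=\prod_{j<k}\sin((\theta_k-\theta_j)/2)$. Integrals
over $\theta$ are taken modulo the simultaneous shift by $2\pi$.

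\begin{lemma}\label{l.spec}
Let $O$ be an observable of one point that vanishes in pieces with fewer than
$m\ge2$ legs. Put $d=h+\bar h$ and $s=h-\bar h\in\mathbb Z$, and suppose that
\[
d<d_m+\frac74,\qquad\text{where}\quad d_m:=\frac{m^2-1}{12}+\frac{3s^2}{m^2}.
\]
If $d\ne d_m$, then $O$ vanishes in pieces with $m$ legs. If $d=d_m$, it vanishes
for each exterior for which
$\int O(0;\theta)V(\theta)e^{is\bar\theta}\,d\theta=0$.
\end{lemma}

\begin{proof}
Fix the exterior and work in the unit disk. By covariance under the automorphism
taking $y$ to $0$, $O(y;\theta)$ is determined by a distribution $O(0;\theta)$ in
$\theta$. Its integral against a smooth function of $\theta$ is smooth in $y$.

Exploration from the $j$th leg is radial $\mathrm{SLE}_6$, with Loewner field
$v_j(y)=y(e^{i\theta_j}+y)/(e^{i\theta_j}-y)$. Apply It\^o's formula to (O2) and
sum over $j$. In the weak sense,
\begin{gather*}
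\mathcal AO+\sum_j\bigl(v_j\p_y+hv_j'+\bar v_j\bar\p_y+\bar h\,\bar v_j'\bigr)O=0,\\
\mathcal A=3\sum_k\p_{\theta_k}^2+\sum_{k\ne j}
\cot\frac{\theta_k-\theta_j}2\,\p_{\theta_k}.
\end{gather*}
We may test this equation against any smooth multiple $\psi$ of $V$. Indeed,
cutting $\psi$ off where two legs are within $\epsilon$ produces terms of size
$O(1/\epsilon)$ on a set of volume $O(\epsilon)$. On that set $O$, tested in $y$,
tends to $0$, because exploration reduces the number of legs with probability
tending to $1$. Since $v_j(0)=0$ and $v_j'(0)=1$, we get
\begin{equation}\label{e.weak}
\int O(0;\theta)\,(\mathcal A^*+md)\psi\,d\theta=0 .
\end{equation}

Let $\kappa_k=(m+1)/2-k$ and
$\psi_\alpha=\det(e^{i(\kappa_k+\alpha_k)\theta_l})_{k,l}$, where the differences
$\alpha_k-\alpha_{k+1}$ are nonnegative integers and $\sum\alpha_k=s$. By Fourier
expansion and rotation covariance, $O$ vanishes if it is orthogonal to every
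$\psi_\alpha$. The product of $\psi_\alpha$ with one of the cotangents is again a
trigonometric polynomial. Hence $\mathcal A^*\psi_\alpha$ is a multiple of
$\psi_\alpha$ plus a combination of $\psi_\beta$ with $\beta$ lower in the
dominance order. Comparing coefficients of $e^{i(\kappa+\alpha)\cdot\theta}$, we
find that the multiple is
\[
-\bigl(|\kappa|^2+4\kappa\cdot\alpha+3|\alpha|^2\bigr).
\]
For constant $\alpha$ this is $-md_m$, and $\psi_\alpha$ is proportional to
$Ve^{is\bar\theta}$. For any other $\alpha$ we have $\kappa\cdot\alpha\ge(m-1)/2$
and $|\alpha|^2\ge(s^2+m-1)/m$, so the multiple is at most $-m(d_m+7/4)$. The
lemma follows from \eqref{e.weak} by induction on $\alpha$.
\end{proof}

We now construct the current. Let $\phi_\epsilon(u)=u+\epsilon/(z-u)$, and let
$\phi_\epsilon\Omega$ be the domain bounded by $\phi_\epsilon(\p\Omega)$. For a
piece with four legs, let $\Pi(\Omega)$ be the probability that the two black
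arcs are joined, and let $\tau(z;\Omega)=\p_\epsilon\Pi(\phi_\epsilon\Omega)$ be
the holomorphic derivative at $\epsilon=0$. Set $\tau=0$ when there are fewer
legs.

By Cardy's formula $\Pi$ is a smooth function of the modulus, and $\phi_\epsilon$
is Schiffer's interior variation. So $\tau$ is holomorphic in $z$ and has
exponents $(2,0)$. If $B(z,\rho)\subset\Omega$, then $\phi_\epsilon$ extends into
this disk with Beltrami coefficient of size $|\epsilon|/\rho^2$, whence
\begin{equation}\label{e.tau}
|\tau|\le C\rho^{-2},\qquad
\Pi(\phi_\epsilon\Omega)=\Pi(\Omega)+2\Re(\epsilon\tau)+O(|\epsilon|^2\rho^{-4}).
\end{equation}
By (F2), $\Pi(\phi_\epsilon\Omega)$ is a martingale under explorations of
$\Omega$ away from $z$. Therefore so is $\tau$.

When $\Omega_\rho=\Omega_\rho(z)$ has four legs, define $f(y,\Omega_\rho)$ by
treating $\Omega_\rho$ as the hexagon $z$. Put
\[
t(z;x;y)=\lim_{\rho\to0}\bigl\langle D_{x_1}\cdots D_{x_n}f(y,\Omega_\rho)\;
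\tau(z;\Omega_\rho)\;1_{\{\Omega_\rho\text{ has four legs}\}}\bigr\rangle .
\]
Once at most four legs remain, further exploration does not change the
conditional expectation. Halving $\rho$ therefore changes the bracket by
$O(\rho^{-2+35/12})$, and the limit exists. For the same reason it does not
depend on how the exploration is carried out. Thus $t$ is an observable, with
exponents $(2,0)$ at $z$ and $(5/8,5/8)$ at the other points.

\begin{lemma}\label{l.hol}
For every weight, $t$ is holomorphic in $z$ away from the other points and the
seam.
\end{lemma}

\begin{proof}
By conditioning, it suffices to consider a piece that contains no other point.
The observable $\bar\p t$ has exponents $(2,1)$, and it vanishes when there are
at most four legs.

With six legs, $t=\sum_kf(k)t_k$, where $t_k$ corresponds to the event that legs
$k$ and $k+1$ are joined and the other four reach $z$. Here $d=d_6=3$. Let $I_k$
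be the integral in Lemma~\ref{l.spec} for $\bar\p t_k$. Relabel the legs by
$\theta\mapsto(\theta_2,\dots,\theta_6,\theta_1+2\pi)$ and exchange the colors.
This turns $t_{k+1}$ into $-t_k$, since $\Pi$ becomes $1-\Pi$, and it adds
$\pi/3$ to $\bar\theta$. Hence $I_{k+1}=-e^{-i\pi/3}I_k=\omega I_k$. By
Lemma~\ref{l.hex}, $\sum f(k)I_k=0$, so $\bar\p t=0$.

For $m\ge8$ we have $d<d_m$, and Lemma~\ref{l.spec} applies inductively.
\end{proof}

Let $v$ be holomorphic in a piece, and write $\Lie_u=v(u)\p_u+\frac58v'(u)$. In
the next two statements the contour surrounds all the points in the piece, and
the term at $y$ is absent if $y$ belongs to the exterior. The identities are
between distributions in all the points, \emph{diagonals included}.

\begin{lemma}\label{l.exact}
Suppose that $y\in\Omega$, $f=e_j$ and $F=D_yF_j$. Alternatively, suppose that
$y\notin\Omega$, that $\Omega$ has four legs, and that $F$ is $f(y,\Omega)$ times
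the indicator that the black arcs are joined. Then
\[
\frac1{2\pi i}\oint v\,t\,dz=\Bigl(\sum_i\Lie_{x_i}+\Lie_y\Bigr)
\langle D_{x_1}\cdots D_{x_n}F\rangle .
\]
\end{lemma}

\begin{proof}
In both cases $f=D_zF$. Let $H_\epsilon$ be the correlation on the right,
computed in $\phi_\epsilon\Omega$ at the image points and multiplied by the
factors $|\phi_\epsilon'|^{5/4}$. By (F2) we may compute $H_\epsilon$ and $H_0$
with the same exploration down to $B(z,\rho)$.

If at most two legs remain, the conditional expectations agree. If four remain,
they differ by $f\cdot(\Pi(\phi_\epsilon\Omega_\rho)-\Pi(\Omega_\rho))$. By
\eqref{e.tau},
\[
H_\epsilon-H_0=2\Re(\epsilon t)+o(\epsilon)
+O\bigl(|\epsilon|^2\rho^{-4+5/4}+\rho^{35/12}\bigr).
\]
For $\rho=|\epsilon|^{7/20}$ the last term is $o(\epsilon)$, so
$t=\p_\epsilon H_\epsilon$. The colors near $z$ matter only if every group of
points has four arms. The errors therefore carry the integrable factor of
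Lemma~\ref{l.tree}, and the identity holds across the diagonals.

Compute $\p_\epsilon H_\epsilon$ by the chain rule, after mapping
$\phi_\epsilon\Omega$ to the disk. Each point $u$ contributes
$(z-u)^{-1}\p_uH_0+\frac58(z-u)^{-2}H_0$. The change of domain contributes a term
holomorphic in $z\in\Omega$. Now take residues.
\end{proof}

\begin{theorem}\label{t.ward}
For every weight and every $n\ge0$ there is an observable $B_n(x;y)$ such that,
in every piece,
\[
\frac1{2\pi i}\oint v\,t\,dz=\sum_i\Lie_{x_i}a_i+\Lie_yB_n .
\]
For the weight $e_j$ we have $B_n=C_n$.
\end{theorem}

\begin{proof}
The last assertion is Lemma~\ref{l.exact}. For the first we use induction on the
number of points in the piece, starting from Lemma~\ref{l.hol}. Let $o$ be $y$ if
$y\in\Omega$, and $x_1$ otherwise. Put
\[
\Lambda(v)=\frac1{2\pi i}\oint v\,t\,dz-\sum_i\Lie_{x_i}a_i,\qquad
\Lambda_k=\Lambda\bigl((\cdot-o)^k\bigr).
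\]
If $y\notin\Omega$, we must show that every $\Lambda_k$ vanishes. If
$y\in\Omega$, we set $B_n=\frac85\Lambda_1$, and must show that $\Lambda_k$ for
$k\ge2$ and $\Lambda_0-\p_yB_n$ vanish. Call these quantities the
\emph{defects}.

Near a configuration in which the points are not all equal, deform the contour
into small circles around the groups of coinciding points. Condition on the
outside of a disk about each group and use the induction hypothesis. This shows
that the defects are supported on the total diagonal.

We may then cut off the test function at distance $\rho$ from the diagonal, and
shrink the contour to $|z-o|=2\rho$. If $v$ vanishes to order $k\ge2$ at $o$, the
a priori bounds give $\Lambda(v)=O(\rho^{k-C})$. So $\Lambda(v)$ depends on only
finitely many derivatives of $v$ at $o$.

The expression $\Lambda(v)$ is covariant when $v$ is treated as a vector field.
Hence the nonzero defect with the largest $k$, if there is one, is an observable
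with exponents $(13/8-k,5/8)$ at $o$. It is a finite sum of transversal
derivatives of the delta function of the diagonal. Take a nonzero coefficient $O$
of highest order, with $a$ holomorphic and $b$ antiholomorphic derivatives. If
there are $l$ points besides $o$, then $O$ is an observable of one point with
\[
d=\tfrac94-k-\tfrac34\,l-a-b,\qquad s=1-k-a+b ,
\]
where $a=b=0$ if $l=0$.

If $y\notin\Omega$, then $O$ vanishes in pieces with at most four legs, by
Lemma~\ref{l.exact}. Since $d\le9/4<35/12$, Lemma~\ref{l.spec} shows that it
vanishes in all pieces.

If $y\in\Omega$, then $O$ vanishes in pieces without legs, because there $f_j$ is
a constant multiple of $e_j$. As $k\ne1$, either $d\le0$ or $(d,s)$ is one of
\[
(\tfrac94,1),\quad(\tfrac32,1),\quad(\tfrac34,1),\quad(\tfrac12,0),\quad
(\tfrac12,2),\quad(\tfrac14,-1).
\]
For $|s|=1$ the values $d_2,d_4,d_6,\dots$ are $1,\frac{23}{16},3,\dots$. For
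$s=0$ they are $\frac14,\frac54,\dots$, and for $s=2$ they are all at least $2$.
In every case $d\ne d_m$ and $d<d_m+7/4$ for all $m$. So again $O=0$, a
contradiction.
\end{proof}

\section{The scaling limit on the cylinder}\label{s.cyl}

By Russo's formula, $\nu_\delta^{(n)}(\lambda)$ is $\delta^{3n/4}$ times the sum
of $\E[D_{x_1}\cdots D_{x_n}N]$ over distinct sites, per unit length of the
cylinder. By Appendix~\ref{a.bounds} it is at most $n!\,C^{n+1}$ in absolute
value, uniformly in $\delta$ and in bounded $\lambda$. At $\lambda=0$ it has a
limit $\nu_n$, by (F2) and dominated convergence. (For $n=0$, note that
$\E[N]=2T\nu_\delta(0)+O(1)$ in $\cyl_T$ by RSW.) By Vitali's theorem,
$\nu_\delta$ converges locally uniformly to a real analytic function $\nu$ on
$\mathbb R$. It is even, by color symmetry.

For $j=1,2$, let $c_n=\int_{\cyl^n}C_n(x;y)\,dx$, where $C_n$ is computed on the
infinite cylinder. Define formal series $u_j(\lambda)=\sum_nc_n\lambda^n/n!$.
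Since $F_1-F_2=\frac32N$,
\begin{equation}\label{e.nu}
\nu'=\tfrac23(u_1-u_2).
\end{equation}

\begin{lemma}\label{l.ode}
These series satisfy
\[
\lambda u_1'=\Bigl(\frac53-\frac2{\sqrt3}\,\nu\Bigr)u_1,\qquad
\lambda u_2'=\Bigl(\frac53+\frac4{\sqrt3}\,\nu\Bigr)u_2 .
\]
\end{lemma}

\begin{proof}
Fix $j$ and $n$, drop the index $j$, and indicate the weight by a superscript.
Compute differences of points in the strip bounded by the seam. By
\eqref{e.seam}, both $\tilde t=t^f+\mu(z-y)t^e$ and
$\tilde a_i=a_i^f+\mu(x_i-y)C_n$ are independent of the seam. Apply
Theorem~\ref{t.ward} in small disks about the points, with $v=1$ for $f$ and with
$v=z-y$ for $e$. We obtain, in $\cyl_T$,
\begin{equation}\label{e.global}
\frac1{2\pi i}\oint\tilde t\,dz=\sum_i\p_{x_i}\tilde a_i
+\mu\,\frac{5-3n}8\,C_n+\p_yB_n^f ,
\end{equation}
where the contour consists of the two circles $|\Re z|=T-1$.

Test \eqref{e.global} against $T^{-1}\varphi(\Re y/T)\prod_i\psi(\Re x_i)$. Here
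$\varphi$ is supported in $(-\frac12,\frac12)$ and has integral $1$, while $\psi$
equals $1$ on $[3-T,T-3]$ and vanishes outside $[2-T,T-2]$. The left side
requires a strand from $y$ of length at least $T/2-3$. After integration by
parts, so does the first sum. Both tend to $0$ as $T\to\infty$. The next term
tends to $\mu(5-3n)c_n/8$.

For the last term we claim that, uniformly for $|\Re y|\le T/2$,
\begin{equation}\label{e.far}
\int B_n^f(x;y)\prod_i\psi(\Re x_i)\,dx
=-2\sqrt3\,\Re y\,\sum_{k=0}^n\binom nk\nu_kc_{n-k}+o(T).
\end{equation}
Among $n+1$ fixed disjoint annuli about $y$, one contains no $x_i$. A partition
of unity and the formula $B_n=\frac85\Lambda_1$ therefore express the left side
through finitely many integrals of $t$ and $a_i$, in which $z$ or $x_i$ is within
distance $1$ of $y$. The same integrals, with the weight $e$, give $C_n$.

Let $S=(\log T)^2$. Call $x_i$ \emph{near} if it is linked to $y$ by a chain of
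points with steps at most $S$, and \emph{far} otherwise. On each side of the near
points there is a gap of length $S-1$. Recolor white a band in the middle of each
gap, which makes the three resulting regions independent. With probability
$1-O(e^{-cS})$, each band has non-contractible loops on both sides within its
gap. The exceptional event depends only on the gaps, and contributes $o(1)$.

Off this event, the recoloring does not affect $e$ or $g$. Moreover $\Delta$ is
the difference $\Delta'$ between the numbers of non-contractible loops in the
right and left regions, plus a term which does not depend on the colors of the
far points. This term and $g$ have mean size $O(S)$. By Lemmas~\ref{l.fp}
and~\ref{l.tree}, they contribute at most a power of $S$.

The contribution of $\sqrt3\,\Delta'e$ factorizes. Suppose that $k$ given points
are far. The near points give $c_{n-k}+o(1)$. The far points contribute only when
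they all lie on the same side, and they give
$\nu_k\bigl((T-\Re y)-(T+\Re y)\bigr)+O(S)$. This proves \eqref{e.far}.

Since $\p_y\Re y=1/2$, we conclude that
\[
\mu\,\frac{5-3n}8\,c_n=\sqrt3\sum_{k=0}^n\binom nk\nu_kc_{n-k}.
\]
With $\mu=4$ and $\mu=-2$, these are the two equations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.cyl}]
We first evaluate $u_1$ to first order. The second equation gives $u_2(0)=0$.
Then $u_1(0)=0$ by \eqref{e.nu}, because $\nu$ is even. Covariance under
$z\mapsto e^{2\pi z}$ shows that $C_1=A\,|\pi/\sinh\pi(x-y)|^{5/2}$ for $j=1$.
The same map and the complex beta integral give, for $0<a<1/2$,
\[
\int_{\cyl}\Bigl|\frac\pi{\sinh\pi z}\Bigr|^{4a}d^2z
=(2\pi)^{4a-2}\,\pi\,\gamma(a)^2\,\gamma(1-2a).
\]
The finite part at $a=5/8$ is the analytic continuation of this expression. Since
$\gamma(-1/4)=-16\gamma(3/4)$,
\begin{equation}\label{e.slope}
u_1'(0)=-16\sqrt2\,\pi^{3/2}\,\gamma(5/8)^2\,\gamma(3/4)\,A<0 .
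\end{equation}

The series $u_j$ solve linear equations with a regular singular point at $0$. So
they converge and extend to all $\lambda>0$, and \eqref{e.nu} persists by
analyticity. Lemma~\ref{l.mass} below, which does not use the present section,
shows that $\nu(\lambda)\le C\exp(-\lambda^{4/3}/C)$. Put
\[
\zeta(\lambda)=\frac2{\sqrt3}\int_\lambda^\infty\nu(s)\,\frac{ds}s .
\]
Then $u_1=-b_1\lambda^{5/3}e^{\zeta}$ and $u_2=-b_2\lambda^{5/3}e^{-2\zeta}$ for
some constants $b_j$. As $\nu$ is bounded and $\zeta\to0$, \eqref{e.nu} forces
$b_1=b_2=:b$, and $b>0$ by \eqref{e.slope}. Now \eqref{e.nu} reads
\begin{equation}\label{e.zeta}
(\lambda\zeta')'=c^{8/3}\lambda^{5/3}\bigl(e^\zeta-e^{-2\zeta}\bigr),\qquad
c^{8/3}:=\frac{4b}{3\sqrt3}.
\end{equation}
Hence $\eta(r)=\zeta(r/c)+\frac23\log r$ solves \eqref{e.eta}, and $\nu$ is given
by the formula in the theorem. Moreover $e^\eta=-c^{2/3}u_1/(b\lambda)$, so
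$\eta$ is bounded near $0$ and
\[
e^{\eta(0)}=\frac{4\,|u_1'(0)|}{3\sqrt3\,c^2}.
\]
Comparing with \eqref{e.conn} and \eqref{e.slope} gives the stated value of
$c^2$.
\end{proof}

\section{The discrete correlation length}

It remains to identify the decay rate of $\nu$ with the correlation length.

\begin{lemma}\label{l.mass}
Let $p=1/2-\lambda\delta^{3/4}$ with $\lambda$ large. Uniformly as $\delta\to0$,
\[
\log\nu_\delta(\lambda)=-\frac1{\delta\,\xi(p)}+O(\log\lambda),\qquad
\frac1{\delta\,\xi(p)}\asymp\lambda^{4/3}.
\]
\end{lemma}

\begin{proof}
Return to hexagons of area $1$, so that the circumference is $R=1/\delta$. Let
$\ell=(1/2-p)^{-4/3}$, so that $R/\ell=\lambda^{4/3}$. By Kesten's relation and
(F1), RSW estimates hold up to scale $\ell$, black connections decay
exponentially beyond that scale, and $\xi\asymp\ell$; see \cite{No}.

For $s\ge2\ell$, let $q(s)$ be the probability that a black path starting in a
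given box of size $\ell$ crosses a horizontal strip of height $s$. Paths whose
diameter exceeds a large multiple of $s$ are negligible, so only $O(s/\ell)$
boxes matter at each height. The Harris and BK inequalities, with RSW circuits
for gluing, then give $q(2s)=(s/\ell)^{O(1)}q(s)^2$. Iterating, we find
\[
\log q(s)=-s/\xi+O(\log(s/\ell)).
\]
The rate is $1/\xi$ because the decay rate of connections is a norm, symmetric
about the vertical axis.

Every non-contractible black cluster contains a crossing of the fundamental
strip. By the BK inequality, $\nu_\delta\le C(R/\ell)\,q(R)$. Conversely, a
crossing of half the strip between two given boxes can be glued to a crossing of
the other half between their mirror images. This produces a non-contractible
black circuit, in a window of length $O(R)$, with probability at least
$(R/\ell)^{-C}q(R/2)^2$. Independently, the next window contains a white circuit
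with probability bounded below. The lower bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
By \eqref{e.zeta}, the positive function $\zeta$, which tends to $0$, satisfies
$\zeta''+\zeta'/\lambda=(3+o(1))\,c^{8/3}\lambda^{2/3}\zeta$. Comparison with the
functions $\exp(-m'\lambda^{4/3})$ gives
\[
\log\zeta(\lambda)\sim-m\lambda^{4/3},\qquad m=\frac{3\sqrt3}4\,c^{4/3}.
\]
Integrating \eqref{e.zeta} from $\lambda$ to $\infty$ shows that $\log\nu$ has
the same asymptotics.

Fix a large $\lambda_0$. As $p\uparrow1/2$, choose admissible values of $\delta$
such that $\lambda=(1/2-p)\delta^{-3/4}\to\lambda_0$. By Theorem~\ref{t.cyl} and
Lemma~\ref{l.mass}, every limit point of $(1/2-p)^{-4/3}/\xi(p)$ equals
$\lambda_0^{-4/3}\bigl(-\log\nu(\lambda_0)+O(\log\lambda_0)\bigr)$. Letting
$\lambda_0\to\infty$ gives $1/\xi(p)\sim m\,(1/2-p)^{4/3}$. Since
$G(r)\sim Ar^{-5/2}$, the limit in the theorem is
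\[
\frac A{m^{3/2}}=\Bigl(\frac4{3\sqrt3}\Bigr)^{3/2}\frac A{c^2}
=\frac1{4\cdot3^{3/4}\,\pi^{3/2}\,\gamma(5/8)^2}.\qedhere
\]
\end{proof}

\appendix
\section{Appendix: a priori bounds}\label{a.bounds}

Let $x_0,\dots,x_n$ be distinct sites. Number $x_1,\dots,x_n$ so that each $x_k$
is as far as possible from $\{x_0,\dots,x_{k-1}\}$, and let $r_k$ be the minimum
of that distance and $1$. Let $r_0\in[\delta,1]$ be given. Call an annulus
$\{s<|z-x_k|<2s\}$ \emph{free} if $s<r_k/32$ and it contains none of the points.

\begin{lemma}\label{l.tree}
The probability that four alternating arms cross every free annulus is at most
$C^{n+1}\prod_{k=0}^n(\delta/r_k)^{5/4}$, uniformly in $p$.
\end{lemma}

\begin{proof}
Consider dyadic $s<r_j/32$, and call $(j,s)$ bad if $\{s/2<|z-x_j|<4s\}$ contains
one of the points. The annuli that are not bad are disjoint, since for $j<k$
those about $x_k$ lie within distance $|x_k-x_j|/16$ of $x_k$.

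If $(j,s)$ is bad, let $x_k$ be the first point in $\{s/4<|z-x_j|<8s\}$. Then
$k>j$, and the ordering gives $s/4\le r_k\le8s$. The points $x_j$ with $r_j>32s$
are $32s$-separated, so each $k$ arises from a bounded number of bad pairs. Thus
there are $O(n)$ bad pairs. Apply (F1) to each maximal run of good scales.
\end{proof}

We now list the consequences used above. Take $x_0=y$.

\medskip\noindent\emph{Small scales.}
If fewer than four interfaces cross a small annulus, the colors inside do not
affect the topology outside. If such an annulus separates $y$ from $z$, all
weights vanish. Hence
\[
|a_i|\le C\min(|x_i-y|,1)^{-5/4}\prod_{k\ge1}r_k^{-5/4}.
\]
The first factor is absent for correlations of $N$, and for $t$ when $z$ is away
from the other points.

Each $r_k<1$ is the distance to an earlier point, so $\prod r_k^{-\beta}$ is
locally integrable for $\beta<2$. Let $d$ be the distance from $y$ to the points
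other than $x_i$. If $|x_i-y|\ge d/4$, then two of the $r_k$ are $O(|x_i-y|)$,
and $|a_i|\le C\prod r_k^{-15/8}$. Similarly, the factor $d^{-1/2}$ that follows
Lemma~\ref{l.fp} only raises $5/4$ to $7/4$.

\medskip\noindent\emph{Unbounded weights.}
For fixed $n$, choose a thin horizontal strip away from all the points, and let
$X$ be the number of interfaces crossing it. Then $|f_j|\le C(1+X)$. By RSW, $X$
has $L^q$ norms $O(T)$, and it is independent of small disks about the points. So
the bounds above hold in $\cyl_T$ with an extra factor $T$.

\medskip\noindent\emph{Large scales.}
For bounded $\lambda$, a band of unit length contains a monochromatic
non-contractible circuit with probability bounded below. Such a circuit between
two of the points makes the correlations of $F_j$ and $N$ vanish. If it lies
between $y$ and $z$, all weights vanish. For points spread over a length $K$, the
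bounds for $F_j$ and $N$ thus gain a factor $C^ne^{-K/C}$.

In summing over positions, each point either lies within distance $1$ of one of
at most $n$ earlier points, or lies anywhere in a length $2K$. Therefore
\[
|\nu_\delta^{(n+1)}(\lambda)|\le C^{n+1}\sum_{K\ge1}e^{-K/C}(Cn+2K)^n
\le n!\,C_1^{\,n+1}.
\]

\end{document}
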